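# The Chow ring of an arbitrary LLSS eightfold and the action of its involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a multiplicative Chow–Künneth decomposition for every Lehn–Lehn–Sorger–van Straten eightfold, and for the Fano variety of lines of every smooth cubic fourfold. We determine the action of the antisymplectic involution of the eightfold on zero-cycles, and on homologically trivial cycles of every codimension. Laterveer obtained the action on zero-cycles for eightfolds birational to a Hilbert scheme. We also prove the Beauville–Voisin conjecture, and Vial's conjectural description of Voisin's filtration, for all these eightfolds.

## 1. Introduction

We work over $\mathbb C$, with rational coefficients. Let $Y\subset\mathbb P^5$ be a smooth cubic fourfold with hyperplane class $H$, and let $F$ be its variety of lines. Whenever we mention the LLSS eightfold $Z$ of $Y$ [LLSS], we assume that $Y$ contains no plane. Points of $Z$ are represented by generalized twisted cubics $C\subset Y$. Its polarization $h$ has Beauville–Bogomolov square $q(h)=2$. Its antisymplectic involution $\iota$ sends a general $C$, lying on a cubic surface $S\subset Y$, to a curve of class $2H-C$ on $S$.

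A Chow–Künneth decomposition $\mathfrak h(X)=\bigoplus\mathfrak h^i(X)$ is *multiplicative* (MCK) if the product maps $\mathfrak h^i\otimes\mathfrak h^j$ to $\mathfrak h^{i+j}$. The groups $CH^i_{(j)}(X)=CH^i(\mathfrak h^{2i-j}(X))$ then make the Chow ring bigraded. We call $j$ the *grade*. Voisin's subgroup $S_d\,CH_0(X)$ is spanned by the points whose orbit under rational equivalence has dimension at least $d$ [Vo3].

### Previous results

* Laterveer [La] computed $\iota_*$ on $CH_0(Z)$ when $Z$ is birational to the Hilbert scheme of a K3 surface. This covers countably many divisors in moduli. For arbitrary $Z$ he treated $S_4$ and a subgroup of $S_3$. He identified the lack of an MCK decomposition as the obstacle to extending his results on $Z/\iota$.
* Bloch's conjecture for (anti)symplectic maps has since been proved for K3 surfaces [CL], and in many cases for moduli spaces on twisted K3 surfaces [LYZ, CLZZ]. The very general $Z$ is not such a moduli space.
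* Vial [Vi] constructed a coalgebra grading on the birational motive of $Z$. He conjectured a description of $S_\bullet$ by exterior powers, and proved it for $F$, for generalized Kummer varieties and for moduli spaces on K3 surfaces.
* Fu–Laterveer–Vial [FLV] showed that $\mathfrak h(Z)$ is a summand of a sum of twists of $\mathfrak h(Y^4)$. They proved the Franchetta property for $Z$, and hence the Beauville–Voisin conjecture for *very general* $Z$.
* Shen–Vial [SV] conjectured that all hyperkähler varieties have an MCK decomposition. For very general $F$ they proved the weaker statement that the Chow ring is bigraded. To my knowledge, their conjecture was open for every locally complete family of varieties of dimension greater than two.

### New results

**Theorem A.** *Every $F$ and every $Z$ has an MCK decomposition for which the Chern classes have grade $0$. The decomposition of $Z$ is preserved by $\iota$. For every $Z$, the subring of $CH^*(Z)$ generated by all divisors and Chern classes injects into cohomology.*

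Put $K=CH_1(Y)_{\rm hom}$. If $z\in Z$ is represented by $C$, put $\alpha_z=[C]-H^3\in K$. We shall construct a linear isomorphism $D\colon K\to CH^2_{(2)}(Z)$. For $a\in K$ define the zero-cycle
$$\langle a\rangle=\frac{h^8}{1680}-\frac{h^6D(a)}{120}+\frac{h^4D(a)^2}{24}-\frac{h^2D(a)^3}{12}+\frac{D(a)^4}{24}.$$

**Theorem B.** *Let $Z$ be any LLSS eightfold and $z\in Z$ any point.*

1. *We have $[z]=\langle\alpha_z\rangle$ and $\iota_*[z]=\langle-\alpha_z\rangle$. Moreover $CH_0(Z)=\bigoplus_{j=0}^4CH^8_{(2j)}(Z)$, and $\iota$ acts on the $j$-th summand by $(-1)^j$.*
2. *One can write $\alpha_z=a_1+a_2+a_3+a_4$ with $a_i\in K$ and $a_i\times a_i=0$. For any such expression,*
$$\iota_*[z]=\sum_{I\subset\{1,2,3,4\}}(-2)^{4-|I|}\Big\langle\sum_{i\in I}a_i\Big\rangle .$$
3. *For $0\le d\le4$ we have $S_d\,CH_0(Z)=\bigoplus_{j\le4-d}CH^8_{(2j)}(Z)$. Furthermore, $[z]\in S_d\,CH_0(Z)$ if and only if $([z]-\langle0\rangle)^{\times(5-d)}=0$.*

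Part (2) is the formula of [La] with no K3 surface present: the $a_i$ take the place of the classes $x_i-o$. Part (3) proves [Vi, Conjecture 1] for $Z$.

Let $\mathbb L$ be the Lefschetz motive, and let $\mathfrak t$ be the primitive motive of $Y$, twisted to have weight $2$. Write $\mathfrak h(Z)^\pm$ for the eigenmotives of $\iota$, and $\mathbb S_{2,1}$ for the Schur functor of the partition $(2,1)$.

**Theorem C.** *For every $Z$ there are isomorphisms of Chow motives*
$$\begin{aligned}\mathfrak h(Z)^+\cong{}&\mathrm{Sym}^4\mathfrak t\oplus\mathbb L\,\mathbb S_{2,1}\mathfrak t\oplus(1+\mathbb L+2\mathbb L^2+\mathbb L^3+\mathbb L^4)\,\mathrm{Sym}^2\mathfrak t\\&\oplus(\mathbb L+2\mathbb L^2+2\mathbb L^3+2\mathbb L^4+\mathbb L^5)\,\mathfrak t\oplus\mathfrak a^+,\\[2pt]
\mathfrak h(Z)^-\cong{}&(1+\mathbb L+\mathbb L^2)\,\mathrm{Sym}^3\mathfrak t\oplus(\mathbb L+\mathbb L^2+\mathbb L^3)\,\mathfrak t^{\otimes2}\\&\oplus(1+\mathbb L+2\mathbb L^2+2\mathbb L^3+2\mathbb L^4+\mathbb L^5+\mathbb L^6)\,\mathfrak t\oplus\mathfrak a^-,\end{aligned}$$
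*where $\mathfrak a^\pm$ are finite sums of powers of $\mathbb L$.*

Since $\mathfrak a^\pm$ carry no homologically trivial cycles, this determines $\iota$ on all of $CH^*(Z)_{\rm hom}$. The next statement settles the expectation formulated in the introduction of [La].

**Corollary D.** *For every $Z$, consider a zero-cycle on $Z/\iota$ that is a product of cycles of codimension at most $2$ and at most one cycle of codimension $3$. It is a multiple of $h^8$.*

**Method.** We show that integrating any product of universal classes over $F$ or $Z$ gives a cycle on $Y^m$ that is a polynomial in diagonals and hyperplane classes. The point is to do this for *all* $m$, whereas the Franchetta theorem of [FLV] covers $m\le4$. The key step is Proposition 3.1. The surrounding formalism is modelled on the distinguished cycles of [FV].

## 2. Tautological systems

Write $\int_X$ for push-forward along a factor $X$. Let $V=H^4(Y,\mathbb Q)_{\rm prim}$, of dimension $22$, with intersection form $(\ ,\ )$. Put
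$$\tau=\Delta_Y-\tfrac13\sum_{i=0}^4H^i\times H^{4-i},\qquad\mathfrak t=(Y,\tau)\otimes\mathbb L^{-1}.$$
For $\gamma\in CH^*(X\times Y)$ write $\tau\gamma=\tau\circ\gamma$. The projector $\tau$ kills multiples of $H$ and cycles restricted from $X\times\mathbb P^5$. Recall that $CH^i(Y)$ injects into cohomology for $i\ne3$, and that $\tau_*CH^3(Y)=K$.

Let $R(Y^m)\subset CH^*(Y^m)$ be the algebra generated by the classes $H_i$ and $\tau_{ij}$. Let $\widetilde R(Y^m)$ be obtained by adjoining the pull-backs of $CH^2(Y)$. By [FLV, Proposition 1], $\widetilde R(Y^m)$ injects into cohomology for $m\le2b_{\rm tr}+1$, where $b_{\rm tr}\ge2$ is the rank of the transcendental cohomology. In particular,
$$\widetilde R(Y^m)\text{ injects into cohomology for }m\le5.\tag{2.1}$$
Thus, with $o=H^4/3$ and $i,j,k$ distinct,
$$H_i\tau_{ij}=0,\qquad\tau_{ij}^2=22\,o_io_j,\qquad\tau_{ij}\tau_{ik}=o_i\tau_{jk}.$$
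So for every $m$, the algebra $R(Y^m)$ is spanned by exterior products of copies of $\tau$ and powers of $H$. These algebras are stable under pull-back and push-forward along projections and diagonals. The space $\tau^{\otimes m}R(Y^m)$ is spanned by the *matchings* $\tau_{i_1i_2}\cdots\tau_{i_{m-1}i_m}$, all of codimension $2m$. By the invariant theory of $O(V)$, their classes span $(V^{\otimes m})^{O(V)}$ and are independent for $m\le44$. Hence $R(Y^m)$ injects into cohomology for $m\le44$.

Let $\mathcal T$ be the pseudo-abelian category generated by the motives $\mathfrak h(Y^m)\otimes\mathbb L^r$, allowing only morphisms from $R$. Its objects are summands of sums of motives $\mathfrak t^{\otimes k}\otimes\mathbb L^r$, to which we assign weight $2k+2r$. The description by matchings gives two facts.

* **(W)** There are no nonzero morphisms in $\mathcal T$ between different weights. So each object has a weight grading, compatible with morphisms and tensor products, which lifts the cohomological grading.
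* **(O)** Cohomology is a tensor functor from $\mathcal T$ to graded representations of $O(V)$. On objects involving only $k\le4$ it is fully faithful, even after restriction to $SO(V)$.

**Definition 2.1.** A *tautological system of level $n$* on a smooth projective variety $X$ is a collection of graded subalgebras $T(X^a\times Y^b)\subset CH^*(X^a\times Y^b)$, for $a,b\ge0$, such that:

1. it is stable under permutations of factors, and under pull-back and push-forward along projections;
2. $T(Y^b)=R(Y^b)$;
3. $\Delta_X=\sum_ig_i\circ f_i$, with homogeneous $f_i\in T(X\times Y^{k_i})$, $g_i\in T(Y^{k_i}\times X)$ and $k_i\le n$.

Its elements are called *tautological*.

**Lemma 2.2.** *A tautological system of level $n$ identifies $\mathfrak h(X)$ with an object of $\mathcal T$, in such a way that tautological correspondences are the morphisms of $\mathcal T$. The weight grading is an MCK decomposition, and tautological cycles have grade $0$. The algebra $T(X^a\times Y^b)$ injects into cohomology if $na+b\le44$.*

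*Proof.* The $f_i$ and $g_i$ define morphisms $f\colon\mathfrak h(X)\to M$ and $g\colon M\to\mathfrak h(X)$ with $gf=1$, where $M=\bigoplus\mathfrak h(Y^{k_i})\otimes\mathbb L^{r_i}$. By (1) and (2), the idempotent $fg$ belongs to $\mathcal T$, and $\mathfrak h(X)\cong(M,fg)$. For the same reason, composition with tensor powers of $f$ and $g$ identifies tautological correspondences with morphisms of $\mathcal T$. The small diagonal $\Delta_{12}\Delta_{13}$ is tautological, so (W) gives multiplicativity and the assertion on grades. Finally, $f^{\otimes a}$ embeds $T(X^a\times Y^b)$ in a sum of algebras $R(Y^m)$ with $m\le na+b$. ∎

**Lemma 2.3.** *Let $\xi\in CH^*(X\times Y)$. Suppose that, for all $m$,*

$(*)$ *every product $\gamma$ of pull-backs to $X\times Y^m$ of homogeneous components of $\xi$ satisfies $\int_X\gamma\in R(Y^m)$.*

*Then $\xi$ belongs to a collection $T$ satisfying (1) and (2).*

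*Proof.* Consider the algebra on $X^a\times Y^{b+m}$ generated by $R(Y^{b+m})$ and the pull-backs of the components of $\xi$. Let $T(X^a\times Y^b)$ be the sum, over all $m$, of its push-forwards. Using disjoint sets of auxiliary factors $Y$ shows that $T$ is closed under products. Stability under pull-backs and under $\int_Y$ is clear. To integrate a monomial over one factor $X$, collect the terms involving that factor and apply $(*)$ and the projection formula. ∎

## 3. Points on a line

In Sections 3 and 4, **$Y$ is very general**. In particular it contains no plane, and $V$ contains no nonzero Hodge class.

Let $L=\mathbb P(U)\subset F\times Y$ be the universal line, and put $g=c_1(U^\vee)$ and $c=c_2(U^\vee)$. Let $L_m$ be the $m$-th fibre power of $L$ over $F$. For a homogeneous polynomial $\gamma\in\mathbb Q[g,c]$, let $\theta_m(\gamma)$ be the push-forward of $\gamma\cap[L_m]$ to $Y^m$. Put $p_F=\tau[L]\in CH^3(F\times Y)$.

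**Proposition 3.1.** *For all $m$ and $\gamma$, we have $\theta_m(\gamma)\in R(Y^m)$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. The push-forward of $H^i$ from $L$ to $F$ lies in $\mathbb Q[g,c]$. So applying $\Delta_Y-\tau$ to one factor of $\theta_m(\gamma)$ gives a sum of cycles $H^j\times\theta_{m-1}(\gamma')$. It therefore suffices to treat $\tau^{\otimes m}\theta_m(\gamma)$.

*Case 1: $m=1$.* Let $\Lambda$ be the universal line over $G=\mathrm{Gr}(2,6)$. In $\Lambda\times_{\mathbb P^5}Y$, the variety $L$ is the zero scheme of a regular section of the rank $3$ bundle $\ker(\mathrm{Sym}^3U^\vee\to\mathcal O(3))$. Hence $\theta_1(\gamma)$ is restricted from $\mathbb P^5$.

*Case 2: $m\ge2$ and $\deg\gamma>0$.* On $L_m$ we have
$$c=H_1(g-H_1),\qquad g=H_1+H_2-[x_1=x_2].$$
Since $\tau$ kills multiples of $H$, it follows that
$$\tau^{\otimes m}\theta_m(c\gamma')=0,\qquad\tau^{\otimes m}\theta_m(g\gamma')=-\tau^{\otimes m}\Delta_{12*}\theta_{m-1}(\gamma').$$
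The induction hypothesis applies.

*Case 3: $\gamma=1$ and $m\ne4$.* For a general line $\ell$ there is a unique plane $\Pi_\ell$ with $\Pi_\ell\cap Y=2\ell+\varphi(\ell)$. Voisin's map $\varphi\colon F\dashrightarrow F$ has degree $16$ [Vo2]. (Its eigenspaces on $CH^*(F)$ are used in [SV].) Choose a smooth projective model $b\colon\widetilde F\to F$ on which $\varphi$ and $\ell\mapsto\Pi_\ell$ are morphisms.

As $Y$ contains no plane, the intersection of the family of planes with $\widetilde F\times Y$ is flat over $\widetilde F$. Its cycle is therefore $2b^*[L]+\varphi^*[L]$. This class is restricted from $\widetilde F\times\mathbb P^5$, so
$$\varphi^*p_F=-2\,b^*p_F\quad\text{in }CH^3(\widetilde F\times Y).$$
Multiply the $m$ pull-backs of this identity on $\widetilde F\times Y^m$ and integrate over $\widetilde F$. We get
$$16\,\tau^{\otimes m}\theta_m(1)=(-2)^m\,\tau^{\otimes m}\theta_m(1).$$
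Hence $\tau^{\otimes m}\theta_m(1)=0$.

*Case 4: $\gamma=1$ and $m=4$.* For $1\le k\le4$, let $\Lambda_k$ be the $k$-th fibre power of $\Lambda$ over $G$, with evaluation map $e\colon\Lambda_k\to(\mathbb P^5)^k$. The scheme $e^{-1}(Y^k)$ is cut out by $k$ equations in a smooth variety of dimension $8+k$. It is finite over $G\setminus F$, and its part over $F$ is $L_k$, of dimension $4+k$. So it has pure dimension $8$, and
$$e_*[e^{-1}(Y^k)]=(e_*[\Lambda_k])|_{Y^k}\in R(Y^k).$$
Every component other than $L_4$ dominates $G$. Such a component has multiplicity one, because a general line is transverse to $Y$.

Let $\nu_k\in CH_8(Y^k)$ be the push-forward of the closure of the locus where the line is transverse and the $k$ points are distinct. Sorting components by which points coincide, we see that $e_*[e^{-1}(Y^k)]$ is the sum of $\nu_k$, of diagonal push-forwards of cycles $\nu_j$ with $j<k$, and, when $k=4$, of a positive multiple of $\theta_4(1)$. Successively, $\nu_1,\nu_2,\nu_3$ lie in $R$. Since $Y$ is a cubic, $\nu_4=0$. Therefore $\theta_4(1)\in R(Y^4)$. ∎

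Lemma 2.3, applied to $[L]$, gives a collection $T(F^a\times Y^b)$ satisfying (1) and (2). It contains $g=[L]^*H^2$. It also contains $\mathrm{ch}(\mathcal O_L)$, by Grothendieck–Riemann–Roch (GRR): the normal bundle of $L$ has class $T_Y-T_{L/F}$, whose Chern classes are polynomials in $H$ and $g$.

## 4. From lines to twisted cubics

### 4.1. Results used

Let $\mathcal A=\langle\mathcal O,\mathcal O(1),\mathcal O(2)\rangle^\perp\subset D^b(Y)$, and let $\mathrm{pr}$ be the left adjoint of its inclusion. The Serre functor of $\mathcal A$ is $[2]$. Its numerical Grothendieck group, with the form $-\chi$, has a basis $\lambda_i=[\mathrm{pr}\,\mathcal O_\ell(i)]$, $i=1,2$, with $\lambda_i^2=2$ and $\lambda_1\lambda_2=-1$.

We use the stability condition of [BLMS]. Its central charge is an isomorphism $\mathbb R\lambda_1\oplus\mathbb R\lambda_2\to\mathbb C$, and stability with given phase is open in families [BL+]. By [LPZ, Theorems 1.1 and 1.2]:

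* $F$ is the moduli space of stable objects of class $\lambda_1+\lambda_2$. The object $P_\ell$ attached to $\ell$ sits in a triangle $\mathcal O(-1)[1]\to P_\ell\to I_\ell$.
* $Z$ is the moduli space of stable objects of class $2\lambda_1+\lambda_2$. The object attached to an aCM twisted cubic $C$ on a cubic surface $S$ is $E_C=\ker(\mathcal O_Y^3\to I_{C/S}(2))$. For the other curves, the same formula holds in the Grothendieck group.

The universal family $\mathcal E$ on $Z\times Y$ has rank $3$ and may be twisted. Fix $y\in Y$. Let $\xi_Z$ be the cube root, with constant term $3$, of the Chern character of the untwisted complex $\mathcal E^{\otimes3}\otimes\det(\mathcal E|_{Z\times y})^{-1}$. If $\rho\colon B\to Z$ classifies an untwisted family $\mathcal E_B$, then
$$\rho^*\xi_Z=\mathrm{ch}(\mathcal E_B)\exp\big(-c_1(\mathcal E_B|_{B\times y})/3\big).\tag{4.1}$$

Let $X$ be $F$ or $Z$, of dimension $2n$. Let $\xi$ be the Chern character of a universal family if $X=F$, and $\xi=\xi_Z$ if $X=Z$. Write $\xi^\vee=\sum(-1)^i\xi_i$, and put
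$$w=-\int_Y\mathrm{pr}_{13}^*\xi^\vee\cdot\mathrm{pr}_{23}^*\xi\cdot\mathrm{td}(Y)\in CH^*(X\times X).$$
Up to a twist, this is minus the Chern character of the relative Ext complex. Let $c_i(w)$ be the associated Chern classes. Then
$$\Delta_X=c_{2n}(w),\qquad w|_{\Delta_X}=\mathrm{ch}(T_X)-2.\tag{4.2}$$
The first identity is Markman's formula [Ma1, Theorem 1]; see [MZ] and [FFZ, Proposition 5.2] for the present setting. The second holds because the relative self-Ext sheaves are $\mathcal O,T_X,\mathcal O$. Twisting does no harm. Indeed, both identities can be checked after pull-back to a Severi–Brauer variety, and $c_{2n}(w)$ is invariant under twists because $w$ has rank $2n-2$ and $c_{2n-1}(w)=0$.

Finally, we use Voisin's map $\psi\colon F\times F\dashrightarrow Z$ of degree $6$ [Vo3, Proposition 4.8]. It is defined on pairs of disjoint lines [Mu]. It pulls the symplectic form back to the difference of the two symplectic forms, so it is étale there. Put $\alpha_\ell=[\ell]-H^3/3$. The construction of $\psi$ gives
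$$\alpha_{\psi(\ell,\ell')}=\alpha_\ell-\alpha_{\ell'}.\tag{4.3}$$

### 4.2. Duality and extensions

For $E\in\mathcal A$ put $\mathbb DE=\mathrm{pr}(E^\vee)$, using the derived dual. Serre duality gives $\mathrm{Ext}^*(\mathcal O(i),E^\vee)=0$ for $i=1,2$. Hence there is a triangle
$$R\Gamma(E^\vee)\otimes\mathcal O\to E^\vee\to\mathbb DE.\tag{4.4}$$
Dualizing it and applying $\mathrm{pr}$ shows that $\mathbb D^2\cong\mathrm{id}$. Since $\mathcal O_\ell^\vee=\mathcal O_\ell(1)[-3]$, we have
$$Q_\ell:=\mathbb DP_\ell=\mathrm{pr}(\mathcal O_\ell(1))[-2],$$
an object of class $\lambda_1$.

Applying these functors in families gives $\mathcal Q=\mathrm{pr}(\mathcal O_L(1))[-2]$ and $\mathcal P=\mathbb D\mathcal Q$ on $F\times Y$, with fibres $Q_\ell$ and $P_\ell$. Their Chern characters lie in $T(F\times Y)$ by GRR. The functor $\mathrm{pr}$ does not change $\tau\,\mathrm{ch}$, so
$$\tau\,\mathrm{ch}(\mathcal Q)=p_F+\cdots,\qquad\tau\,\mathrm{ch}(\mathcal P)=-p_F+\cdots,\tag{4.5}$$
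where the dots have codimension at least $4$. We take $\xi_F=\mathrm{ch}(\mathcal P)$.

Each $Q_\ell$ is stable. Indeed, a nonzero semistable object $G$ has $\mathrm{ext}^1(G,G)=[G]^2+2\hom(G,G)\ge4$. By Mukai's lemma [HMS, Lemma 2.7], the sum of these numbers over the Harder–Narasimhan factors of $Q_\ell$ is at most $\mathrm{ext}^1(Q_\ell,Q_\ell)=\mathrm{ext}^1(P_\ell,P_\ell)=4$. Thus $Q_\ell$ is semistable. It is stable because its class is primitive.

Choose $k\in\mathbb Z$ and an ordering $\{\mathcal G,\mathcal G'\}=\{\mathcal P,\mathcal Q[2k]\}$ such that the phases of the fibres satisfy $\phi<\phi'<\phi+1$. The functor $[2k]\circ\mathbb D$ exchanges $G_\ell$ and $G'_\ell$.

**Lemma 4.1.** *Every nonsplit extension $G_\ell\to E\to G'_{\ell'}$ is stable.*

*Proof.* The stable factors of $E$ have phases in $[\phi,\phi']$. Their classes are therefore nonnegative integral combinations of the lattice basis $[G_\ell],[G'_{\ell'}]$. If $E$ is not stable, it has exactly two such factors. Its first Harder–Narasimhan factor $A$ is then stable of phase $\phi'$. Since $\mathrm{Hom}(A,G_\ell)=0$, the composite $A\to E\to G'_{\ell'}$ is nonzero. It is thus an isomorphism, and the extension splits. ∎

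We parametrize these extensions, following Chen's approach to Voisin's map [Ch]. By stability and Serre duality, $\mathrm{Ext}^i(G'_{\ell'},G_\ell)=0$ for $i\ne1,2$. Also $\chi(G'_{\ell'},G_\ell)=-1$. So the relative Ext complex on $F\times F$ is represented by vector bundles $N^1\to N^2$ with $\mathrm{rk}\,N^1-\mathrm{rk}\,N^2=1$.

In the bundle of lines $\mathbb P(N^1)$, let $B$ be the zero scheme of $\mathcal O(-1)\to N^2$. Let $[B]^{\rm vir}\in CH_8(B)$ be the localized top Chern class, $\pi\colon B\to F\times F$ the projection, and $\zeta=c_1(\mathcal O_B(1))$. The projective bundle formula and GRR give
$$\pi_*(\zeta^j\cap[B]^{\rm vir})=c_j(N^2-N^1)\in T(F\times F)\qquad(j\ge0).\tag{4.6}$$
On $B\times Y$ there is a universal extension $\mathcal G\otimes\mathcal O_B(1)\to\mathcal E_B\to\mathcal G'$, nonsplit on every fibre. By Lemma 4.1 it defines, after an even shift, a morphism $\rho\colon B\to Z$. Write $\rho_*[B]^{\rm vir}=\delta[Z]$. By (4.1) and (4.5),
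$$\rho^*(\tau\xi_Z)=\pm\pi^*(p_F^{(1)}-p_F^{(2)})+(\text{codimension}\ge4),\tag{4.7}$$
where superscripts refer to the two factors $F$.

Let $p_Z$ be the codimension $3$ part of $\tau\xi_Z$. The formula for $E_C$ gives $p_{Z*}[z]=\tau_*[C]=\alpha_z$. For $X=F$ or $Z$, write $D_X=p_X^*$, on both Chow groups and cohomology. For $X=F$ put $h=g$.

**Lemma 4.2.** *We have $\delta\ne0$. For $X=F$ or $Z$, there is an orthogonal decomposition $H^2(X)=\mathbb Qh\oplus D_X(V)$, and $q(D_Xa)=-(a,a)$ for $a\in V$.*

*Proof.* For $F$ this is [BD]. Recall the Fujiki relation $\int_Xx^{2n}=(2n-1)!!\,q(x)^n$. By (4.6) with $j=0$ and (4.7),
$$105\,\delta\,q(D_Za)^4=\int_{F\times F}(D_Fa\otimes1-1\otimes D_Fa)^8=630\,(a,a)^4.$$
So $\delta\ne0$, and $q(D_Za)=\kappa(a,a)$ for some $\kappa\in\mathbb Q^\times$.

Let $\omega$ span $H^{3,1}(Y)$. By (4.3) and the Bloch–Srinivas argument, $\psi^*D_Z\omega=D_F\omega\otimes1-1\otimes D_F\omega$. Repeating the computation with $\psi$ and $a=\omega+\bar\omega$ gives $\kappa^4=1$. For this $a$ we have $q(D_Za)>0>(a,a)$, so $\kappa=-1$. Finally, $D_Z(V)\perp h$ because $V$ has no Hodge classes, and $b_2(Z)=23$. ∎

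### 4.3. The tautological systems

**Proposition 4.3.** *Let $X=F$ or $Z$, of dimension $2n$, and let $p=p_X$. There is a tautological system of level $n$ on $X$ with the following properties.*

* **(a)** *It contains $p$, $h$ and the Chern classes of $X$. The morphism $(h,{}^tp)\colon\mathbb L\oplus\mathfrak t\to\mathfrak h^2(X)$ is an isomorphism.*
* **(b)** *There are correspondences $\Gamma_0,\dots,\Gamma_n$ such that every $x\in X$ satisfies $p_*[x]=\alpha_x$ and $[x]=\sum_{k=0}^n\Gamma_{k*}(\alpha_x^{\times k})$.*
* **(c)** *If $X=Z$, the graph of $\iota$ is tautological, $\iota^*h=h$, and $(\iota\times1)^*p=-p$.*

*Proof.* We first check $(*)$ for $\xi_Z$. Let $\gamma$ be a product as in $(*)$. By (4.1), $\rho^*\gamma$ is a polynomial in $\zeta$ with coefficients in $T(F^2\times Y^m)$. By (4.6) and Section 3,
$$\delta\int_Z\gamma=\int_{[B]^{\rm vir}}\rho^*\gamma\in R(Y^m).$$
As $\delta\ne0$, Lemma 2.3 applies. So for both varieties we have a collection satisfying (1) and (2) and containing $\xi=\xi_X$. By (4.5), (4.7) and $\delta\ne0$, we have $\tau\xi_i=0$ for $i\le2$.

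For (3) we argue as in [Bü, FLV]. Decompose $\xi$ using $\Delta_Y=\tau+\frac13\sum H^i\times H^{4-i}$. Then $w$ is a sum of exterior products of elements of $T(X)$, and of terms $\pm{}^t(\tau\xi_j)\circ(\tau\xi_i)$. The latter factor through $Y$ and have codimension $i+j-4\ge2$. Each monomial of $c_{2n}(w)$ contains some number $k\le n$ of them, so it factors through $Y^k$ by correspondences in $T$. Thus (4.2) gives (3), and shows that the Chern classes are tautological.

(a) By Lemma 4.2, the representation $H^2(X)$ is the sum of $V$ and a line, on which $SO(V)$ acts trivially. By (O), ${}^tp$ and a nonzero tautological divisor give an isomorphism $\mathbb L\oplus\mathfrak t\cong\mathfrak h^2(X)$. That divisor is a multiple of $h$, since $X$ has Picard number one.

(b) The restriction $\xi|_{x\times Y}$ is a fixed polynomial in $H$, plus or minus $\alpha_x$. Hence $w|_{x\times X}$ is a fixed class, plus or minus $(\tau\xi)^*\alpha_x$. The last class has components only in codimension at least $2$. Now expand $[x]=c_{2n}(w|_{x\times X})$.

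(c) Since $\delta\ne0$, the morphism $\rho$ is surjective. So, up to even shift, every object parametrized by $Z$ is a nonsplit extension $G_\ell\to E\to G'_{\ell'}$. Applying $[2k]\circ\mathbb D$ gives a nonsplit extension of $G'_\ell$ by $G_{\ell'}$, which is stable by Lemma 4.1. Thus $\mathbb D$ defines a morphism $Z\to Z$.

This morphism is $\iota$. Indeed, let $C$ lie on a smooth cubic surface $S$, and let $C'$ have class $2H-C$. Then $\mathcal O_S(C')^\vee=\mathcal O_S(C)[-2]$. Dualizing $E_C\to\mathcal O^3\to\mathcal O_S(C')$ gives $\mathbb DE_C=\mathrm{pr}(\mathcal O_S(C))[-1]=E_{C'}$.

Now (4.1) and (4.4) give, for some $r\in\mathbb Q$,
$$(\iota\times1)^*\xi=\Big(\xi^\vee-\int_Y\xi^\vee\,\mathrm{td}(Y)\Big)e^{rh}.\tag{4.8}$$
This class is tautological. Hence so is the graph $(\iota\times1)^*c_8(w)$. Applying $\tau$ in codimension $3$ gives $(\iota\times1)^*p=-p$. Finally $\iota^*h=h$, as the Picard number is one. ∎

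### 4.4. Two identities

Make $\bigoplus_mCH^*(X\times Y^m)^{\mathfrak S_m}$ a commutative algebra as follows: intersect on $X$, take the exterior product on the factors $Y$, and average over permutations. We use this also when $X$ is a point. From now on, powers and products of $p$, of $\tau$ and of elements of $K$ are taken in these algebras. Put
$$b_j=(-1)^j(2n-2j-1)!!\,q(h)^{n-j}\qquad(0\le j\le n),$$
with $(-1)!!=1$.

**Lemma 4.4.** *The following identities hold in Chow groups:*
$$\int_Xh^ep^r=\begin{cases}b_j\cdot(\text{sum of all matchings on }Y^{2j})&\text{if }(e,r)=(2n-2j,2j),\\0&\text{otherwise,}\end{cases}\tag{4.9}$$
$$\sum_{e\equiv\varepsilon\ (2)}\binom{n+1}{e}h^e\,p^{n+1-e}\big(\tau/q(h)\big)^{\lfloor e/2\rfloor}=0\qquad(\varepsilon=0,1).\tag{4.10}$$

*Proof.* The left side of (4.9) is a combination of matchings on $Y^r$, and has codimension $3r+e-2n$. So it vanishes unless $r$ is even and $r+e=2n$. In that case $r\le8$, and it is determined by its cohomology class. That class is computed by Lemma 4.2 and the polarized Fujiki relation.

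By the Bogomolov–Verbitsky relation, $x^{n+1}=0$ for every $x\in H^2(X,\mathbb C)$ with $q(x)=0$. Apply this to $x=D_Xa\pm sh$, where $s^2=(a,a)/q(h)$, and take the sum and the difference. Polarizing in $a$ gives (4.10) in cohomology. By Lemma 2.2 it holds in the Chow group. ∎

## 5. Specialization and proof of Theorem A

Now let $Y=\{f=0\}$ be arbitrary. Choose a cubic form $f'$ such that the coefficients of $f+sf'$ are algebraically independent over $\mathbb Q$. The Puiseux field $\Omega=\bigcup_N\mathbb C((s^{1/N}))$ is algebraically closed and has the cardinality of $\mathbb C$. So some field isomorphism $\Omega\cong\mathbb C$ carries $f+sf'$ to the equation of a very general cubic.

The varieties $F$ and $Z$ and the space of twisted cubics form smooth projective families over $\mathbb C[[s]]$, with $h$ and $\iota$ defined in the family. Specialization from the geometric generic fibre commutes with products, pull-backs, push-forwards and Chern classes [Fu, §20.3]. By smoothness, every point of a special fibre is the specialization of an $\Omega$-point. Specializing all the cycles constructed above therefore gives:

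> *Proposition 4.3 and Lemma 4.4 hold for every $F$ and every $Z$.*

From now on we write $D=p^*$.

*Proof of Theorem A.* The first two assertions follow from Lemma 2.2 and Proposition 4.3.

By Proposition 4.3(a), $CH^1(Z)=\mathbb Qh\oplus D(\tau_*CH^2(Y))$. Consider a monomial $\gamma=\gamma_0D(\beta_1)\cdots D(\beta_r)$, with $\gamma_0\in T(Z)$ and $\beta_j\in CH^2(Y)$. Let $f_i,g_i$ be as in Definition 2.1. Then $f_{i*}\gamma$ is obtained from an element of $R(Y^{k_i+r})$ by multiplying by $\beta_1\times\dots\times\beta_r$ and integrating over $Y^r$. The spanning set of $R$ shows that $f_{i*}\gamma\in\widetilde R(Y^{k_i})$.

Now let $\gamma$ be a homologically trivial linear combination of such monomials. As $k_i\le4$, (2.1) gives $f_{i*}\gamma=0$ for all $i$. Hence $\gamma=\sum g_{i*}f_{i*}\gamma=0$. ∎

Proposition 4.3(a) also shows that $D\colon K\to CH^2_{(2)}(X)$ is an isomorphism.

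## 6. Zero-cycles: proof of Theorem B

### 6.1. Part (1)

Let $X=F$ or $Z$. In the spirit of [MZ, Vi], define the *moments*
$$m_k=(p^k)_*\colon CH_0(X)\to CH^*(Y^k),\qquad m_k[x]=\alpha_x^k.$$
By Proposition 4.3(b), a zero-cycle is determined by $m_0,\dots,m_n$. For $a\in K$ and $0\le j\le n$, put
$$\langle a\rangle_j=\frac{h^{2n-2j}D(a)^j}{j!\,b_j}\in CH^{2n}_{(2j)}(X).$$
For $X=Z$, their sum is the cycle $\langle a\rangle$ of the introduction. We claim that
$$m_k\langle a\rangle_j=\begin{cases}a^j&\text{if }k=j,\\0&\text{otherwise.}\end{cases}\tag{6.1}$$

Indeed, $m_k(h^{2n-2j}D(a)^j)$ is obtained from $\int_Xh^{2n-2j}p^{j+k}$ by contracting $j$ factors with $a$. By (4.9) it vanishes unless $k=j$. If $k=j$, a matching that joins two contracted factors contributes zero, since the self-intersection of $a$ lies in $CH^6(Y)=0$. Each of the other $j!$ matchings contributes $b_ja^j$. This proves (6.1).

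Comparing moments gives $[x]=\sum_j\langle\alpha_x\rangle_j$. Hence $CH_0(X)=\bigoplus_{j=0}^nCH^{2n}_{(2j)}(X)$, and the $j$-th summand is spanned by the cycles $\langle a\rangle_j$. On this summand $m_j$ is injective and the other moments vanish. In particular,
$$[x]\in\bigoplus_{j\le n-d}CH^{2n}_{(2j)}(X)\iff\alpha_x^{n+1-d}=0.\tag{6.2}$$
On $Z$ we have $\iota^*h=h$ and $\iota^*D(a)=-D(a)$. This proves (1).

### 6.2. Constant cycle subvarieties

A subvariety of $X$ is a *constant cycle subvariety* if all its points have the same class in $CH_0(X)$.

**Lemma 6.1.** *Let $X=F$ or $Z$. If $x$ lies on a constant cycle subvariety of dimension $d$, with $1\le d\le n$, then $\alpha_x^{n+1-d}=0$.*

*Proof.* Write $\alpha=\alpha_x$, and let $\Sigma\to X$ be a resolution of the subvariety. Choose dual bases $\beta_i,\beta_i'$ of $\tau_*CH^2(Y)$, and put $\tau_{\rm tr}=\tau-\sum\beta_i\times\beta_i'$. This projector is the identity on $K$ and kills $CH^i(Y)$ for $i\ne3$.

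*Step 1: $\tau_{\rm tr}\gamma=0$ for every smooth connected projective variety $E$ and every $\gamma\in CH^2(E\times Y)$.* Let $S\subset X$ be a smooth complete intersection surface with class proportional to $h^{2n-2}$, and let $p_S=p|_{S\times Y}$. By (4.9), $\tau$ is a multiple of $p_S\circ{}^tp_S$. The cycle ${}^tp_S\circ\gamma$ is a divisor on $E\times S$. Since $H^1(S)=0$, it is a sum of pull-backs from the two factors. Now $p_{S*}$ maps $CH^0(S)$ to $CH^1(Y)$ and $CH^1(S)$ to $CH^2(Y)$. Both groups are killed by $\tau_{\rm tr}$.

*Step 2: $(\tau_{\rm tr}p)|_{\Sigma\times Y}=\Sigma\times\alpha$.* The difference vanishes on every fibre over $\Sigma$. By Bloch–Srinivas it is supported over a divisor of $\Sigma$. It is thus a sum of push-forwards of cycles $\gamma$ as in Step 1. Since it is fixed by $\tau_{\rm tr}$, it is zero.

*Step 3.* Take (4.10) with $\varepsilon\equiv d \pmod 2$. Apply $\tau_{\rm tr}$ to every factor $Y$, pull back to $\Sigma$, and integrate over $\Sigma$. By Step 2 only the term $e=d$ survives. As $\int_\Sigma h^d>0$, we obtain
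$$\alpha^{n+1-d}\,\tau_{\rm tr}^{\lfloor d/2\rfloor}=0.$$
For $r\ge1$, contracting two factors of $\alpha^j\tau_{\rm tr}^r$ along the diagonal gives a positive multiple of $\alpha^j\tau_{\rm tr}^{r-1}$. Indeed, $\alpha$ contracted with $\alpha$ gives $0$, and $\alpha$ contracted with $\tau_{\rm tr}$ gives $\alpha$. Two copies of $\tau_{\rm tr}$ give $\tau_{\rm tr}$, and one copy contracted with itself gives $b_{\rm tr}>0$. Repeated contraction proves the lemma. ∎

### 6.3. Part (3)

Lemma 6.1 and (6.2) give $S_d\,CH_0(Z)\subset\bigoplus_{j\le4-d}CH^8_{(2j)}(Z)$. For the converse it suffices to prove
$$CH^8_{(2k)}(Z)\subset S_{4-k}\,CH_0(Z)\qquad(0\le k\le4).$$
We may assume that $Y$ is very general. Indeed, specialization is surjective on $CH_0$ and respects grades, and the flat limit of a constant cycle subvariety is a constant cycle subvariety of the same dimension.

The case $k=4$ is trivial. The case $k=0$ follows from the inclusion already proved, because the cubic $Y$ embeds in $Z$ [LLSS] and $CH_0(Y)=\mathbb Q$.

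The variety $F$ contains a constant cycle surface $W_0$ and a uniruled prime divisor $W_1$ [Vo3, §4]. Put $W_2=F$. Every point of $W_i$ lies on a constant cycle subvariety of dimension $2-i$. Moreover, $\langle a\rangle_i\in CH_0(F)$ is supported on $W_i$. For $i=0$ this follows from Lemma 6.1, and for $i=1$ it holds because $[W_1]$ is a nonzero multiple of $g$.

For $k=1,2,3$, take $(i,j)=(1,0),(2,0),(2,1)$ respectively. The lines meeting a given line form a set of dimension two, while $\dim W_i\ge3$. So a general point of $W_i\times W_j$ is a pair of disjoint lines. By moving on a resolution of $W_i\times W_j$, we can represent $\langle a\rangle_i\times\langle-a\rangle_j$ by a combination of such pairs. Each pair lies on a constant cycle subvariety of $F\times F$ of dimension $4-k$, and $\psi$ is étale at that pair. Hence the image $\eta$ of this cycle under $\psi$ lies in $S_{4-k}\,CH_0(Z)$.

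By (4.3), (6.1) and the binomial formula, $m_k\eta=\binom ki a^k$ and all other moments of $\eta$ vanish. Thus $\eta=\binom ki\langle a\rangle_k$. These cycles span $CH^8_{(2k)}(Z)$, which proves the equality of filtrations.

By (6.2), it remains to show that $\alpha_z^r=0$ if and only if $([z]-\langle0\rangle)^{\times r}=0$. The first cycle is the image of the second under $p^{\otimes r}$. Conversely, $[z]-\langle0\rangle=\sum_{j\ge1}\langle\alpha_z\rangle_j$. Its $r$-th exterior power is therefore a sum of images, under correspondences, of cycles $\alpha_z^m$ with $m\ge r$.

### 6.4. Part (2)

To find the $a_i$ we may again assume, by specialization, that $Y$ is very general. Since $\rho$ is surjective, (4.7) gives $\alpha_z=\alpha_\ell-\alpha_{\ell'}$ for some lines $\ell,\ell'$.

We now use triangles, as in [SY]. For general $\ell$, the lines meeting $\ell$ form a smooth projective surface. It has an involution exchanging the two other sides of a triangle through $\ell$ [Vo1, §3]. Since $W_1$ is ample, its intersection with this surface meets its own image under the involution. So there is a plane section $\ell+\ell_1+\ell_2$ of $Y$ with $\ell_1,\ell_2\in W_1$. This is a closed condition on $\ell$, so it holds for all $\ell$. Then $\alpha_\ell=-\alpha_{\ell_1}-\alpha_{\ell_2}$, and $\alpha_{\ell_i}^2=0$ by Lemma 6.1. Doing the same for $\ell'$ gives the $a_i$.

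By (6.1), the injective map $\sum_{k\le4}m_k/k!$ sends $\langle a\rangle$ to $e^a$, truncated above degree $4$. Since $a_i^2=0$,
$$\sum_I(-2)^{4-|I|}\prod_{i\in I}e^{a_i}=\prod_{i=1}^4(e^{a_i}-2)=\prod_{i=1}^4(1-a_i)=e^{-\alpha_z}.$$
The formula now follows from part (1). ∎

## 7. All codimensions

*Proof of Theorem C.* Isomorphisms of motives specialize, so let $Y$ be very general. The motives $\mathfrak h(Z)^\pm$ belong to $\mathcal T$ and involve at most four factors $\mathfrak t$. By (O), it suffices to compute $H^*(Z)^\pm$ as graded representations of $SO(V)$.

Write $\widetilde H=\mathbb Q\oplus H^2(Z)\oplus\mathbb Q=N\oplus V$. Here $N$ has trivial $SO(V)$-action and is graded like $1+\mathbb L+\mathbb L^2$. Under the Looijenga–Lunts–Verbitsky algebra $\mathfrak{so}(\widetilde H)$, the decomposition into irreducible modules is [GKLR, §3]
$$H^*(Z)=V_{(4)}\oplus V_{(2,1)}\oplus V_{(2)}\oplus\mathbb Q,$$
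where $V_{(4)}$ is the subalgebra generated by $H^2$. The resulting action of $SO(V)$ agrees with the one from (O). Indeed, both are defined over $\mathbb Q$ and induce the Hodge structure of $H^*(Z)$, and the Hodge group of $V$ is $SO(V)$.

Let $\mu$ be the composite of $\iota^*$ with the action of $-1\in SO(V)$. It is a graded algebra involution that is trivial on $H^2$. So it commutes with $\mathfrak{so}(\widetilde H)$ and acts by a sign on each summand. The sign on $V_{(4)}$ is $+1$. The sign on $\mathbb Q$ affects only $\mathfrak a^\pm$.

To find the other two signs, consider $\overline H=H^4(Z)/\mathrm{Sym}^2H^2(Z)$. The summand $V_{(2,1)}$ contributes $V\oplus\mathbb Q$ to $\overline H$, and $V_{(2)}$ contributes $\mathbb Q$.

By (4.2), the Künneth components of $\xi=\xi_Z$ generate the ring $H^*(Z)$. Those obtained from powers of $H$ are $SO(V)$-invariant. Hence the copy of $V$ in $\overline H$ is the image of $\xi_4^*(V)$. By (4.8), $\iota^*$ acts trivially on that image. Thus $\mu=-1$ on $V_{(2,1)}$.

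The class $c_2(Z)$ is $\mathfrak{so}(H^2)$-invariant and is not proportional to the dual Beauville–Bogomolov class [Ma2, §1]. It is therefore nonzero in $\overline H$. As it is fixed by $\mu$, we get $\mu=+1$ on $V_{(2)}$.

Finally, up to shifts of grading,
$$V_{(4)}\oplus V_{(2)}\oplus\mathbb Q\cong\mathrm{Sym}^4\widetilde H=\bigoplus_k\mathrm{Sym}^{4-k}N\otimes\mathrm{Sym}^kV,$$
$$V_{(2,1)}\oplus\widetilde H\cong\mathbb S_{2,1}\widetilde H=\mathbb S_{2,1}N\oplus(N^{\otimes2}\otimes V)\oplus(N\otimes V^{\otimes2})\oplus\mathbb S_{2,1}V.$$
Apart from the summand $\mathbb Q$, the involution $\iota^*$ acts on the terms of degree $k$ in $V$ by $(-1)^k$ in the first line. It acts on those of $V_{(2,1)}$ by $(-1)^{k+1}$. Centring each module in degree $8$ and expanding the powers of $N$ gives the stated formulas. ∎

*Proof of Corollary D.* We have $CH^*(Z/\iota)=CH^*(Z)^\iota$. The motives $\mathfrak h^i(Z)$ vanish for odd $i$, while $\mathfrak h^0(Z)=1$ and $\mathfrak h^2(Z)=\mathbb L\oplus\mathfrak t$. It follows that divisors have grade $0$, and that cycles of codimension $2$ or $3$ have grades at most $2$. Since $CH^2_{(2)}(Z)=D(K)$ is anti-invariant, invariant cycles of codimension $2$ have grades at most $0$.

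The product in question is therefore an invariant zero-cycle with grades at most $2$. By Theorem B(1), it lies in $CH^8_{(0)}(Z)=\mathbb Qh^8$. ∎
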